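\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\def\A{{\mathbb A}}
\def\D{{\mathbb D}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\O{{\mathcal O}}
\def\E{{\mathcal E}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\L{{\mathcal L}}
\def\V{{\mathcal V}}
\def\Kb{{\overline K}}
\def\an{{\rm an}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}

\title[Weight-monodromy for exponential motives]
{Weight-monodromy for tame exponential motives in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

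\begin{abstract}
Over a $p$-adic field, the known cases of Deligne's weight-monodromy
conjecture in dimension $\geq 3$ restrict either the variety or its
reduction. We prove the analogue of the conjecture for the exponential
motive of a tame function on an arbitrary smooth affine variety.
There is no condition on the dimension, on $p$, or on the reduction,
and a general linear function on any smooth affine variety is tame.
The proof uses finite covers and quadratic potentials to make the tangent
bundle stably trivial, and then applies the local purity theorem of
Hansen-Zavyalov. We also prove independence of $l$.
Deligne's conjecture itself is not settled here.
\end{abstract}

\maketitle

\section{Introduction}
\label{Intro}

Fix a finite extension $K$ of $\Q_p$ and a prime $l\neq p$.
Write $C$ for the completion of $\Kb$.
The $l$-adic cohomology of a variety over $K$ carries a weight filtration
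$W$, which comes from Frobenius, and a monodromy filtration $M$, which comes
from inertia (see \S\ref{Filtrations}).
Deligne predicted that each determines the other
(\cite{HodgeI}, \cite{WeilII}).

\begin{conj}[Weight-monodromy conjecture]
\label{WMC}
If $X$ is proper and smooth over $K$ and $V=H^w(X_{\Kb},\Q_l)$, then
$M_iV=W_{w+i}V$ for every $i$.
\end{conj}

This is the form taken by the Riemann hypothesis over finite fields at a
place of bad reduction. Over finite fields, the Riemann hypothesis extends
from varieties to exponential sums, that is, to pairs $(U,f)$ of a variety
and a function. In characteristic $0$ such pairs give the exponential
motives of Fres\'an-Jossen (\cite{FJ}). This paper concerns the
corresponding extension of Conjecture \ref{WMC}.

The role of the Artin-Schreier sheaf is played by Ramero's sheaf $\L_\psi$
on the analytic affine line (\cite{Ramero}). It is the rank one sheaf
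attached to the $\mu_{p^\infty}$-torsor given by the $p$-adic logarithm and
to an injective character $\psi$ of $\mu_{p^\infty}$.
Let $U$ be a variety over $K$, $f:U\to\A^1$ a function, and $\E$ a lisse
$\overline{\Q}_l$-sheaf on $U$ with finite monodromy. We put
$$ U_R=\{|f|\leq R\}\subset U^{\an},\qquad
   H^i_c(U,f,\E)=H^i_c(U_{R,C},\,\E\otimes f^*\L_\psi)\quad(R\gg0). $$
This space is finite dimensional and independent of $R$. After a finite
extension of $K$, it is a representation of $\Gal(\Kb/K)$
(\S\ref{Exponential}). We drop $\E$ from the notation when it is the
constant sheaf of rank one.

Following Katz (\cite{Katz}, 14.13, see also \cite{Sabbah}), we call
$(U,f,\E)$ {\it tame} if the cone of $Rf_!\E\to Rf_*\E$ has lisse
cohomology sheaves on $\A^1$. Informally, $f$ has no critical points at
infinity. This is a condition on the geometry over $\Kb$. It does not
involve the valuation of $K$ and is unrelated to tame ramification.
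Our main result is the following.

\begin{thm}
\label{Main}
Let $U$ be a smooth affine variety of pure dimension $n$ over $K$, and
suppose that $(U,f,\E)$ is tame. Then $H^i_c(U,f,\E)=0$ for $i\neq n$, and
$V=H^n_c(U,f,\E)$ satisfies $M_iV=W_{n+i}V$ for every $i$.
\end{thm}

In Theorem \ref{Independence} we deduce that the Weil-Deligne
representation of $H^n_c(U,f)$ does not depend on $l$.

For comparison, here are the principal cases in which Conjecture \ref{WMC}
has been proved.
\begin{enumerate}
\item $X$ has good reduction (\cite{WeilI}), or dimension $\leq2$
  (\cite{RZ}, \cite{deJong}).
\item $X$ is a threefold with a projective strictly semistable model, and
  $H^2$ of each component of the special fiber is spanned by divisors
  (T.~Ito, \cite{Ito1}).
\item $X$ is uniformized by a Drinfeld upper half space (\cite{Ito2}), or
  has a projective semistable model whose special fiber lifts to
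  characteristic $0$ as a log scheme (\cite{Nakkajima}).
\item $X$ is a set-theoretic complete intersection in a smooth projective
  toric variety (Scholze, \cite{Scholze}). See \cite{Wear} for complete
  intersections in abelian varieties and \cite{BKV} for $p$-adic cohomology.
\item $X$ is hyper-K\"ahler (\cite{ItoZou}).
\end{enumerate}
Automorphic methods give further cases, for instance the classical motives
attached to moments of Kloosterman sums (\cite{FSY}).
Over finite fields, the counterparts of Theorem \ref{Main} are the purity
theorems for exponential sums of Deligne, Katz-Laumon and Denef-Loeser
(\cite{WeilI}, \cite{KL}, \cite{DL}).

The earlier work closest to ours is the theorem of Hansen-Zavyalov
(\cite{HZ}). Building on Scholze's method and on a theorem of Gabber, they
proved a local form of Conjecture \ref{WMC} for rigid spaces which are
\'etale over a polydisc. We combine it with Artin vanishing to get a
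one-sided bound for the middle cohomology of affinoids. Their hypothesis
forces the tangent bundle to be trivial, and the bound cannot be checked
locally on $U$. The main step is therefore to modify $(U,f)$ globally.
Adding a quadratic form to $f$ changes the tangent bundle by a bundle of the
form $\V\oplus\V^\vee$, and we show that a finite cover removes what is
left (Lemma \ref{Key}). For tame $f$, duality gives the opposite bound.

\begin{ex}
\label{Examples}
By Lemma \ref{Criterion}, the following pairs are tame.
\begin{enumerate}
\item $U$ is any smooth closed subvariety of $\A^N$, and $f$ is a linear
  form in a Zariski dense open subset of the dual space.
\item $U=\A^n$, and the leading form of $f$ defines a smooth hypersurface
  in $\P^{n-1}$.
\item $U={\mathbb G}_m^n$, and $f$ is a nondegenerate Laurent polynomial
  whose Newton polytope contains the origin in its interior.
\end{enumerate}
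If such a pair is defined over a number field, Theorem \ref{Main} applies
to it at every finite place.
\end{ex}

\begin{rem}
Theorem \ref{Main} falls short of Conjecture \ref{WMC}, which remains open
even for threefolds. The primitive middle cohomology of every smooth
projective variety occurs as a subquotient of one of the representations in
Theorem \ref{Main}, but we do not obtain it as a direct summand
(Remark \ref{Gap}).
\end{rem}

\section{Weights and the monodromy operator}
\label{Filtrations}

Let $E$ be a finite extension of $\Q_l$, and fix a lift
$\Phi\in\Gal(\Kb/K)$ of the geometric Frobenius. In this section $V$ is a
continuous finite dimensional $E$-representation of $\Gal(\Kb/K)$ on which
the eigenvalues of $\Phi$ are Weil numbers.

\subsection{The two filtrations}

Grouping the generalized eigenspaces of $\Phi$ by weight gives
$V=\bigoplus_kV_k$. The {\it weight filtration} is
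$W_kV=\bigoplus_{j\leq k}V_j$.
An open subgroup of inertia acts unipotently, and its logarithm is the
monodromy operator $N:V\to V(-1)$. If we forget the twist, then
$NV_k\subset V_{k-2}$.
The {\it monodromy filtration} is the unique finite increasing filtration
$M$ such that $NM_i\subset M_{i-2}$ and $N^r:\Gr^M_r\to\Gr^M_{-r}$ is
bijective for all $r\geq0$. It is defined for a nilpotent endomorphism in
any abelian category, and
\begin{equation}
\label{Kernel}
\Ker N^r\subset M_{r-1}
\end{equation}
(\cite{WeilII}, 1.6). By uniqueness, $M_iV=W_{w+i}V$ holds for all $i$
exactly when $N^r:V_{w+r}\to V_{w-r}$ is bijective for all $r\geq1$.
We then call $V$ {\it monodromy-pure of weight $w$}.

\subsection{A one-sided condition}

\begin{defn}
$V$ is {\it bounded by $w$} if $\Ker N^r\subset W_{w+r-1}V$ for all
$r\geq1$.
\end{defn}

This property passes to subrepresentations and to direct sums.
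It holds for $(V,w)$ if and only if it holds for $(V(-s),w+2s)$.
Neither boundedness nor monodromy-purity is affected by a finite extension
of $K$ or $E$, and we shall make such extensions freely.

\begin{lem}
\label{TwoBounds}
If $V$ is bounded by $w$ and $V^\vee$ is bounded by $-w$, then $V$ is
monodromy-pure of weight $w$.
\end{lem}

\begin{proof}
The first assumption shows that $N^r:V_{w+r}\to V_{w-r}$ is injective.
Up to sign, the transpose of this map is
$N^r:(V^\vee)_{-w+r}\to(V^\vee)_{-w-r}$, which is injective by the second
assumption.
\end{proof}

\section{Exponential cohomology}
\label{Exponential}

We regard rigid spaces as adic spaces, and always take their cohomology
after base change to $C$. Cohomology with $E$-coefficients means the
inverse limit of cohomology modulo $\lambda^r$, tensored with $E$, where
$\lambda$ is a uniformizer of $\O_E$.
From \cite{Huber1} we use base change and the projection formula for $Rf_!$
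(5.4, 5.5), Poincar\'e duality (7.5), and the compatibility of $Rf_*$ and
$Rf_!$ with analytification for constructible sheaves (3.8.1, 5.7.2).
We also need the following theorem, which uses that $K$ has characteristic
$0$.

\begin{thm}[Huber, \cite{Huber2}, \S2]
\label{HuberThm}
Let $X$ be a quasi-compact separated rigid space over $K$, and $Z$ a closed
analytic subspace. Then $X\setminus Z$ is the union of quasi-compact open
subspaces $Q_1\subset Q_2\subset\cdots$ with the following property.
For every finite \'etale $X'\to X$, every $l\neq p$, and all sufficiently
large $j$, the maps
$$ H^i_c(Q_j',\Z/l)\longrightarrow H^i_c(X'\setminus Z',\Z/l) $$
are isomorphisms of finite groups. Here $Q_j'$ and $Z'$ are the inverse
images of $Q_j$ and $Z$.
\end{thm}

By d\'evissage, the same $j$ works for $\Z/l^r$, and hence for $E$.

\subsection{The sheaf $\L_\psi$}

For $R\in|K^\times|$ with $R\geq1$, let $\Delta_R$ be the disc $|x|\leq R$.
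Choose $m$ such that $|p^m|R<|p|^{1/(p-1)}$, and enlarge $K$ and $E$ so that
both contain the $p^m$-th roots of unity. The equation
\begin{equation}
\label{Torsor}
y^{p^m}=\exp(p^mx)
\end{equation}
defines a $\mu_{p^m}$-torsor on $\Delta_R$. Its pushout along $\psi$ is the
$\O_E$-sheaf $\L_\psi$. It is compatible with increasing $m$ and $R$, and
its pullback under addition is $\L_\psi\boxtimes\L_\psi$.

A section of (\ref{Torsor}) over $\Delta_{1,C}$ would satisfy $dy=y\,dx$,
which is impossible because $\exp(x)$ does not converge on $\Delta_1$.
Since $\psi$ remains injective modulo $\lambda$, it follows that
$\L_\psi/\lambda$ is not constant on $\Delta_{1,C}$.

For $\F\in D^b_c(\A^1_K,\O_E)$ we put
$$ T^i_R(\F)=H^i_c(\Delta_R,\,\F^{\an}\otimes\L_\psi\otimes E). $$
The groups modulo $\lambda^r$ are finite (\cite{Huber2}, \S2). Thus the
$T^i_R$ form a cohomological functor with finite dimensional values, which
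factors through $D^b_c(\A^1_K,E)$. By the comparison theorem and the
projection formula,
$$ H^i_c(U_R,\,\E\otimes f^*\L_\psi)=T^i_R(Rf_!\E). $$

The next lemma is a form of the basic property of Ramero's Fourier
transform (\cite{Ramero}). We include a proof of the version we need.
It shows in particular that $H^i_c(U,f,\E)$ is well defined.

\begin{lem}
\label{Disc}
Let $\F\in D^b_c(\A^1_K,\O_E)$.
\begin{enumerate}
\item If $\F\otimes E$ has lisse cohomology sheaves, then $T^i_R(\F)=0$ for
  all $i$ and all $R\geq1$.
\item Put $\G=\F^{\an}\otimes^L\L_\psi/\lambda^r$. There is $R_0$,
  independent of $r$, such that for $R'\geq R\geq R_0$ the maps
  $$ H^i_c(\Delta_R,\G)\to H^i_c(\Delta_{R'},\G),\qquad
     H^i_c(\Delta_R,\G)\to H^i(\Delta_R,\G) $$
  are bijective.
\end{enumerate}
\end{lem}

\begin{proof}
We work over $C$. Let $A$ be either a disc $\Delta_R$ or an annulus
$a\leq|x|\leq b$ with $a>1$. Then
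$\tau(x,t)=(x+t,t)$ is an automorphism of $A\times\Delta_1$ over
$\Delta_1$. Let $\F_0$ be a lisse $\O_E/\lambda$-sheaf on $A$ such that
\begin{equation}
\label{Invariant}
\tau^*{\rm pr}_1^*\F_0\cong{\rm pr}_1^*\F_0 .
\end{equation}
By base change, ${\mathcal H}=R^i{\rm pr}_{2!}\,{\rm pr}_1^*
(\F_0\otimes\L_\psi)$ is the constant sheaf on $\Delta_1$ with fiber
$H^i_c(A,\F_0\otimes\L_\psi)$. Pulling back by $\tau$ gives
${\mathcal H}\cong{\mathcal H}\otimes\L_\psi$. As $\L_\psi/\lambda$ is not
constant, ${\mathcal H}=0$. The same applies to $\F_0^\vee$ and
$\psi^{-1}$. By Poincar\'e duality we obtain
\begin{equation}
\label{Vanishing}
R\Gamma_c(A,\F_0\otimes\L_\psi)=0,\qquad
R\Gamma(A,\F_0\otimes\L_\psi)=0 .
\end{equation}

Lisse sheaves on $\A^1_{\Kb}$ are constant. So (1) follows from
(\ref{Vanishing}) with $A=\Delta_R$ and $\F_0$ constant.

For (2), d\'evissage reduces us to $\G=\F_0^{\an}\otimes\L_\psi$, where
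$\F_0$ is one of the finitely many cohomology sheaves of
$\F\otimes^L\O_E/\lambda$. Over a dense open subset of $\P^1$, the sheaf
$\F_0$ is trivialized by a finite cover. At a point above $\infty$, this
cover has an analytic parameter $u^{-1}$ with $u^e=x$ for some $e$.
Hence, for large $R_0$, the restriction of $\F_0$ to $|x|\geq R_0$ is
associated with the $\mu_e$-torsor $u^e=x$.
Increase $R_0$ so that $(1+t/x)^{1/e}$ converges for $|t|\leq1$ and
$|x|\geq R_0$. Then (\ref{Invariant}), and so (\ref{Vanishing}), holds on
every annulus with $R_0\leq a\leq b$.

The first map in (2) is now bijective by the Mayer-Vietoris sequence for
$\Delta_{R'}=\Delta_R\cup\{R\leq|x|\leq R'\}$.
For the second, take $A=\{|x|=R\}$. Its complement $Z$ in $\Delta_R$ is
closed in $\P^1$, so there are maps
$$ R\Gamma_Z(\Delta_R,\G)\to R\Gamma_c(\Delta_R,\G)\to
   R\Gamma(\Delta_R,\G)\to R\Gamma(Z,\G). $$
The composite of the first two has cone $R\Gamma(A,\G)=0$, and the composite
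of the last two has cone $R\Gamma_c(A,\G)[1]=0$. Therefore the middle map is
an isomorphism.
\end{proof}

\subsection{Duality and quadratic potentials}

\begin{lem}
\label{Duality}
If $U$ is smooth of pure dimension $n$ and $(U,f,\E)$ is tame, then
$H^i_c(U,f,\E)^\vee\cong H^{2n-i}_c(U,-f,\E^\vee)(n)$.
\end{lem}

\begin{proof}
For large $R$, the two parts of Lemma \ref{Disc} give Galois equivariant
isomorphisms
$$ T^i_R(Rf_!\E)\cong T^i_R(Rf_*\E)\cong
   H^i(\Delta_R,(Rf_*\E)^{\an}\otimes\L_\psi). $$
By the comparison theorem, the last group is
$H^i(U_R,\E\otimes f^*\L_\psi)$. The dual of $f^*\L_\psi$ is
$(-f)^*\L_\psi$, so the lemma follows from Poincar\'e duality on $U_R$.
\end{proof}

The following is the familiar invariance of an exponential sum under
addition of a split quadratic form.

\begin{lem}
\label{Quadratic}
Let $\V$ be a vector bundle of rank $s$ on $U$. Let $\widetilde U$ be the
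total space of $\V\oplus\V^\vee$, and put
$\widetilde f(x,v,\xi)=f(x)+\xi(v)$. Then
$$ H^{i+2s}_c(\widetilde U,\widetilde f)\cong H^i_c(U,f)(-s). $$
\end{lem}

\begin{proof}
The closed subvariety $\xi=0$ contributes $Rf_!E(-s)[-2s]$ to
$R\widetilde f_!E$. Let $B$ be the complement of the zero section in
$\V^\vee$. The map $(\widetilde f,\xi)$ makes the open subvariety
$\xi\neq0$ an affine space bundle over $\A^1\times B$. Hence its
contribution is geometrically constant on $\A^1$, and Lemma \ref{Disc} (1)
applies to it.
\end{proof}

\subsection{A criterion for tameness}

We recall a standard way to check tameness.

\begin{lem}
\label{Criterion}
Let $X$ be smooth and projective, $D$ a divisor with simple normal
crossings, and $U=X\setminus D$. Let $s_0,s_\infty$ be sections of a line
bundle on $X$. Suppose that the zero set of $s_\infty$ is $D$, and that the
restriction of $s_0$ to every intersection of components of $D$ is
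transversal to the zero section. Then $(U,s_0/s_\infty)$ is tame.
\end{lem}

\begin{proof}
Let $\Gamma\subset X\times\A^1$ be defined by $s_0=ts_\infty$. It is proper
over $\A^1$, and the graph of $s_0/s_\infty$ is an open immersion
$j:U\to\Gamma$ with complement $\Gamma\cap(D\times\A^1)$.
At a point of this complement, let $x_1,\dots,x_k$ be local equations of the
components of $D$ through it. The differentials of $x_1,\dots,x_k$ and
$s_0-ts_\infty$ along $X$ are linearly independent there. So, near the
complement of $U$, the variety $\Gamma$ is smooth over $\A^1$ and this
complement is a relative normal crossings divisor.
Therefore the cone of $j_!E\to Rj_*E$ is locally acyclic over $\A^1$, and
its direct image has lisse cohomology sheaves.
\end{proof}

For Example \ref{Examples} (1), take for $X$ a resolution of the closure of
$U$ in $\P^N$, and let $s_\infty$ be the equation of the hyperplane at
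infinity. The linear forms on $\A^N$ have no common zero on $D$, so
Bertini's theorem applies. For (2) take $X=\P^n$. For (3) take a smooth
projective toric variety whose fan refines the normal fan of the Newton
polytope.

\section{Proof of Theorem \ref{Main}}

We shall prove the following statement, in which $f$ is arbitrary.

\begin{prop}
\label{Bound}
Let $U$ be a smooth affine variety of pure dimension $n$ over $K$, $f$ any
function on $U$, and $\E$ a lisse sheaf with finite monodromy.
Then $H^i_c(U,f,\E)=0$ for $i<n$, and $H^n_c(U,f,\E)$ is bounded by $n$.
\end{prop}

This implies Theorem \ref{Main}. Indeed, apply it to $(U,f,\E)$ and to
$(U,-f,\E^\vee)$. By Lemma \ref{Duality}, the cohomology vanishes outside
degree $n$, the representation $V$ is bounded by $n$, and $V^\vee$ is
bounded by $-n$. Lemma \ref{TwoBounds} then gives the conclusion.

The arithmetic input is the following. We write $\D^N$ for the closed unit
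polydisc.

\begin{thm}[Hansen-Zavyalov, \cite{HZ}, Theorems 1.2.1 and 1.4.3]
\label{HZThm}
Let ${\mathfrak Y}$ be an admissible formal $\O_K$-scheme whose generic
fiber is smooth of pure dimension $n$. Then
$P=R\Psi_{\mathfrak Y}\Q_l[n]$ is a mixed perverse sheaf.
If the generic fiber admits an \'etale morphism to $\D^n$, then $\Gr^M_iP$
is pure of weight $n+i$ for every $i$.
\end{thm}

Here $M$ is the monodromy filtration of $N:P\to P(-1)$ in the category of
perverse sheaves.

\begin{lem}
\label{Affinoid}
Let $Y$ be a smooth affinoid of pure dimension $n$ over $K$ whose tangent
bundle is stably free. Then $H^i_c(Y,\Q_l)=0$ for $i<n$, and
$H^n_c(Y,\Q_l)$ is bounded by $n$.
\end{lem}

\begin{proof}
Choose an affine formal model ${\mathfrak Y}$ of $Y$, with geometric special
fiber $Y_0$, and put $P=R\Psi_{\mathfrak Y}\Q_l[n]$. We first show that
$\Gr^M_iP$ is pure of weight $n+i$.

Embed $Y$ as a closed subspace of $\D^{n+s}$. The normal bundle is stably
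free, so after adding coordinates we may assume that it is free.
Lift a basis of it to $\nu_1,\dots,\nu_s\in\O(Y)^{n+s}$. For
$\varepsilon\in K^\times$ small, consider
$$ Y\times\D^s\longrightarrow\D^{n+s},\qquad
   (y,t)\longmapsto y+\varepsilon\sum_jt_j\nu_j(y). $$
After dividing the last $s$ columns by $\varepsilon$, the tangent map
converges, as $\varepsilon\to0$, to the isomorphism
$T_Y\oplus\O^s\to\O^{n+s}$ given by the $\nu_j$. So the map is \'etale for
small $\varepsilon$, and Theorem \ref{HZThm} applies to
${\mathfrak Y}\times\widehat{\A}^s$.

Nearby cycles commute with pullback along the projection to
${\mathfrak Y}$. (By Elkik's algebraization theorem and \cite{Huber1},
3.5.13, this is the smooth base change theorem.)
The functor ${\rm pr}^*[s]$ is exact on perverse sheaves, so it respects
monodromy filtrations. Moreover a mixed perverse sheaf is pure of weight
$w$ if and only if its image under this functor is pure of weight $w+s$.
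This proves the assertion on $\Gr^M_iP$.

Next, $H^{n+i}_c(Y,\Q_l)=H^i_c(Y_0,P)$, compatibly with the Galois action
(\cite{Huber1}, 5.7). Since $Y_0$ is affine, $H^i_c(Y_0,-)$ vanishes on
perverse sheaves for $i<0$ (\cite{BBD}, 4.1.2). This gives the vanishing
statement. It also shows that $H^0_c(Y_0,-)$ is left exact, whence
$$ \Ker\big(N^r\mid H^0_c(Y_0,P)\big)=H^0_c\big(Y_0,\Ker(N^r\mid P)\big). $$
By (\ref{Kernel}), the perverse sheaf $\Ker(N^r\mid P)$ has weights
$\leq n+r-1$. By \cite{WeilII}, 3.3.1, so does the right hand side.
\end{proof}

The next lemma removes the hypothesis on the tangent bundle.

\begin{lem}
\label{Key}
Let $U$ be a connected smooth affine variety over a field of characteristic
$0$. There exist a finite surjective morphism $U'\to U$, with $U'$ connected
and smooth, and a vector bundle $\V$ on $U'$ such that
$T_{U'}\oplus\V\oplus\V^\vee$ is stably free.
\end{lem}

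We first prove Proposition \ref{Bound}, granting this lemma.

\begin{proof}[Proof of Proposition \ref{Bound}]
The sheaf $\E$ is a direct summand of a sum of copies of $g_*E$ for some
finite \'etale cover $g$ of $U$. So we may assume that $\E=E$ and that $U$
is connected.

Take $g:U'\to U$ and $\V$ as in Lemma \ref{Key}. The morphism $g$ is finite
and flat, and the trace map makes $E$ a direct summand of $g_*E$. Thus
$H^i_c(U,f)$ is a direct summand of $H^i_c(U',f\circ g)$.
Let $s$ be the rank of $\V$, and let $\widetilde U$ be the total space of
$\V\oplus\V^\vee$ over $U'$. It is smooth and affine of dimension $n+2s$,
and its tangent bundle is stably free. By Lemma \ref{Quadratic},
$H^i_c(U,f)(-s)$ is a direct summand of
$H^{i+2s}_c(\widetilde U,\widetilde f)$. Hence the proposition for
$(\widetilde U,\widetilde f)$ implies it for $(U,f)$, and we may assume that
$T_U$ is stably free.

Extend $f$ to a proper morphism $X\to\A^1$, with $U$ open in $X$.
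The inverse image $X_R$ of $\Delta_R$ is quasi-compact and separated, and
$U_R$ is the complement of a closed analytic subspace of it.
Let $X_R^\sharp\to X_R$ be the pullback of the torsor (\ref{Torsor}), and
denote inverse images in $X_R^\sharp$ by the same symbol.
Then $H^i_c(U,f)$ is a direct summand of $H^i_c(U_R^\sharp,E)$.

By Theorem \ref{HuberThm}, there is a quasi-compact open $Q\subset U_R$ such
that $H^i_c(Q^\sharp,E)\to H^i_c(U_R^\sharp,E)$ is bijective for all $i$.
Since $U$ is affine, $U_R$ is an increasing union of affinoid open
subspaces, and one of them, say $Y$, contains $Q$. The factorization
$$ H^i_c(Q^\sharp,E)\longrightarrow H^i_c(Y^\sharp,E)
   \longrightarrow H^i_c(U_R^\sharp,E) $$
shows that $H^i_c(U_R^\sharp,E)$ is a direct summand of $H^i_c(Y^\sharp,E)$
as a Galois representation. Finally, $Y^\sharp$ is finite \'etale over $Y$,
so it is a smooth affinoid with stably free tangent bundle.
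We conclude by Lemma \ref{Affinoid}.
\end{proof}

It remains to construct the cover. As in the covering constructions of
Bloch-Gieseker (\cite{BG}), we use the splitting principle and cyclic
covers. Here we also have to keep track of the tangent bundle of the cover.

\begin{proof}[Proof of Lemma \ref{Key}]
Put $n=\dim U$. For a connected smooth affine variety $S$, let
$H(S)\subset K_0(S)$ be the subgroup generated by $[\O_S]$ and the classes
$[\V]+[\V^\vee]$. These subgroups are compatible with pullback.
Since $S$ is affine, every element of $K_0(S)$ is the class of a vector
bundle modulo $\Z[\O_S]$. So every element of $H(S)$ is of the form
$[\V]+[\V^\vee]$ modulo $\Z[\O_S]$. Also, a vector bundle whose class lies
in $\Z[\O_S]$ is stably free. Applying these remarks to $-[T_{U'}]$, we see
that it suffices to find $U'$ with $[T_{U'}]\in H(U')$.

\begin{claim}
\label{Claim1}
There is a finite surjective morphism $U_1\to U$, with $U_1$ connected and
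smooth, such that $[T_{U_1}]$ is an integral linear combination of classes
of line bundles.
\end{claim}

\begin{proof}[Proof of Claim \ref{Claim1}]
Let $F\to U$ be the bundle of complete flags in $T_U$. The pullback of $T_U$
and the relative tangent bundle both have filtrations with line bundle
quotients. So $[T_F]$ is a sum of classes of line bundles.

Embed $F$ in a projective space and cut it repeatedly by general
hypersurfaces of degree $a\geq n$. Each section is smooth by Bertini's
theorem. Containing a given variety of positive dimension imposes at least
$a+1>n$ linear conditions on a hypersurface, while the fibers over $U$ move
in a family of dimension $n$. Hence, as long as the fibers have positive
dimension, a general hypersurface contains no component of any geometric
fiber (compare \cite{KV}, Lemma 3.1). Each cut therefore lowers the dimension
of every fiber by exactly one.

We end with a smooth variety which is finite and surjective over $U$.
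Its normal bundle in $F$ is a sum of line bundles, so any connected
component can be taken as $U_1$.
\end{proof}

For a line bundle $L$ on $U_1$ and an integer $j\geq2$, put
$$ \theta(L,j)=[L]-[L^{j}]\in K_0(U_1). $$

\begin{claim}
\label{Claim2}
There are line bundles $L_1,\dots,L_k$ on $U_1$ and integers
$j_1,\dots,j_k\geq2$ such that
$[T_{U_1}]+\sum_i\theta(L_i,j_i)\in H(U_1)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{Claim2}]
Since $\dim U_1=n$, we have $(1-[L])^{n+1}=0$ for every line bundle $L$.
Expanding, and using $\sum_j(-1)^j\binom{n+1}{j}=0$, we get
$$ [L]-[\O]=-\sum_{j=2}^{n+1}(-1)^j\binom{n+1}{j}\theta(L,j). $$
By Claim \ref{Claim1}, the class $-[T_{U_1}]$ is therefore an integral
combination of classes $\theta(L,j)$ modulo $H(U_1)$. Moreover
$$ \theta(L,j)+\theta(L^{-1},j)
   =\big([L]+[L^{-1}]\big)-\big([L^j]+[L^{-j}]\big)\in H(U_1). $$
So we may replace $-\theta(L,j)$ by $\theta(L^{-1},j)$, and thus make all
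coefficients nonnegative.
\end{proof}

Line bundles on $U_1$ are globally generated. By Bertini's theorem we can
choose sections $s_i$ of $L_i^{j_i}$ whose zero divisors are smooth
(possibly empty) and meet transversally. In the total space of
$\bigoplus_iL_i$, with tautological sections $y_i$, consider the subvariety
$$ y_i^{j_i}=s_i\qquad(1\leq i\leq k). $$
It is finite and flat over $U_1$. The defining equations have independent
differentials at each of its points: for the indices with $y_i\neq0$ we use
the derivatives in $y_i$, and for the other indices the transversality of
the divisors. Hence it is smooth, with normal bundle
$\bigoplus_iL_i^{j_i}$.

Let $U'$ be a connected component. Then $[T_{U'}]$ is the pullback of
$[T_{U_1}]+\sum_i\theta(L_i,j_i)$, which lies in $H(U')$ by Claim
\ref{Claim2}. This proves Lemma \ref{Key}, and with it Proposition
\ref{Bound} and Theorem \ref{Main}.
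\end{proof}

\begin{rem}
Tameness is used only in Lemma \ref{Duality}. The auxiliary pair
$(\widetilde U,\widetilde f)$ need not be tame. This is why Proposition
\ref{Bound} has to be proved for all functions.
\end{rem}

\section{Independence of $l$ and relation with Conjecture \ref{WMC}}

Let $\psi$ now take values in $\overline{\Q}^\times$. Take two primes
$l,l'\neq p$ and embeddings of $\overline{\Q}$ into $\overline{\Q}_l$ and
$\overline{\Q}_{l'}$. Choose $R$ large enough for both primes, and assume
that $K$ contains $\mu_{p^m}$ as in \S\ref{Exponential}.

\begin{thm}
\label{Independence}
Let $U$ be smooth and affine of pure dimension $n$, and let $(U,f)$ be tame.
Then the Frobenius semisimple Weil-Deligne representations attached to
$H^n_c(U,f)$ for $l$ and for $l'$ correspond to each other under any
isomorphism $\overline{\Q}_l\cong\overline{\Q}_{l'}$ over $\overline{\Q}$.
\end{thm}

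\begin{proof}
Let $\sigma\in\Gal(\Kb/K)$ lift the $d$-th power of the geometric Frobenius,
with $d\geq1$. Mieda proved that, for a smooth quasi-compact separated rigid
space over $K$, the alternating trace of $\sigma$ on $H^*_c(-,\Q_l)$ is an
integer independent of $l$ (\cite{Mieda}).

Choose $Q$ as in the proof of Proposition \ref{Bound}, for both primes at
once. For $\zeta\in\mu_{p^m}$, the operator $\zeta\sigma$ on
$H^*_c(Q^\sharp)$ is the action of $\sigma$ on the cohomology of an
unramified twist of $Q^\sharp$, defined over the unramified extension of $K$
of degree $d$. So its alternating trace is the same for $l$ and $l'$.
Averaging over $\zeta$ against $\psi$, we find that the same holds for the
alternating trace of $\sigma$ on $H^*_c(U,f)$. By Theorem \ref{Main}, only
degree $n$ contributes.

The traces of these elements $\sigma$ determine the semisimplification of
the representation of the Weil group. A monodromy-pure Frobenius semisimple
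Weil-Deligne representation is determined by this semisimplification
(\cite{TY}, Lemma 1.4), so a second application of Theorem \ref{Main}
finishes the proof.
\end{proof}

Finally, we show that exponential cohomology contains the usual cohomology
of $U$ when the function is small. In particular, the monodromy operators in
Theorem \ref{Main} include those of arbitrary smooth affine varieties in the
middle degree.

\begin{prop}
\label{Embedding}
Let $U$ be smooth, affine and geometrically connected of dimension $n$, and
let $f$ be nonconstant. For all sufficiently small $c\in K^\times$, there is
a Galois equivariant injection $H^n_c(U_{\Kb},E)\to H^n_c(U,cf)$.
\end{prop}

\begin{proof}
Fix a closed disc $\Delta$ about $0$ of radius less than $|p|^{1/(p-1)}$.
The section $y=\exp(x)$ trivializes $\L_\psi$ on $\Delta$.
Applying Theorem \ref{HuberThm} to a compactification of $U$, we find a
quasi-compact open $Q\subset U^{\an}$ with
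$H^n_c(Q,E)\cong H^n_c(U_{\Kb},E)$.
Take $c$ so small that $\Delta$ contains $cf(Q)$, the critical values of
$cf$, and the finitely many points where $\F=R(cf)_!\O_E$ is not lisse.
Then $H^n_c(Q,E)$ injects into $H^n_c(\Delta,\F\otimes E)$, because its map
to $H^n_c(U_{\Kb},E)$ factors through this group.

Over $S=\Delta_R\setminus\Delta$, the fibers of $cf$ are smooth and affine
of dimension $n-1$. So the cohomology sheaves of $\F$ modulo $\lambda^r$ are
lisse on $S$ and vanish in degrees $<n-1$. As $S$ is connected and not
proper, a lisse sheaf on it has no nonzero section with proper support.
Hence $H^{n-1}_c(S,\F\otimes\L_\psi)=0$, and
$H^n_c(\Delta,\F\otimes E)\to T^n_R(\F)$ is injective.
\end{proof}

\begin{rem}
\label{Gap}
Let $X$ be smooth, projective and geometrically connected of dimension
$n\geq1$. Let $U$ be the complement of a smooth hyperplane section, and $f$
a general linear form on $U$. Then $(U,cf)$ is tame for every $c\neq0$.
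The primitive part of $H^n(X_{\Kb},E)$ is a quotient of $H^n_c(U_{\Kb},E)$.
For small $c$, the latter is a subrepresentation of the monodromy-pure
representation $H^n_c(U,cf)$. However, boundedness does not pass to
quotients, and for this reason our argument does not prove Conjecture
\ref{WMC} for $X$.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BBD} A. Beilinson, J. Bernstein, P. Deligne,
{\it Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{BKV} F. Binda, H. Kato, A. Vezzani,
{\it On the $p$-adic weight-monodromy conjecture for complete intersections
in toric varieties}, arXiv:2207.00369.

\bibitem{BG} S. Bloch, D. Gieseker,
{\it The positivity of the Chern classes of an ample vector bundle},
Invent. Math. 12 (1971), 112--117.

\bibitem{deJong} A. J. de Jong,
{\it Smoothness, semi-stability and alterations},
Publ. Math. IH\'ES 83 (1996), 51--93.

\bibitem{HodgeI} P. Deligne, {\it Th\'eorie de Hodge I},
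Actes du Congr\`es International des Math\'ematiciens (Nice, 1970),
Tome 1, 425--430.

\bibitem{WeilI} P. Deligne, {\it La conjecture de Weil I},
Publ. Math. IH\'ES 43 (1974), 273--307.

\bibitem{WeilII} P. Deligne, {\it La conjecture de Weil II},
Publ. Math. IH\'ES 52 (1980), 137--252.

\bibitem{DL} J. Denef, F. Loeser,
{\it Weights of exponential sums, intersection cohomology, and Newton
polyhedra}, Invent. Math. 106 (1991), 275--294.

\bibitem{FJ} J. Fres\'an, P. Jossen, {\it Exponential motives},
book manuscript.

\bibitem{FSY} J. Fres\'an, C. Sabbah, J.-D. Yu,
{\it Hodge theory of Kloosterman connections}, arXiv:1810.06454.

\bibitem{HZ} D. Hansen, B. Zavyalov,
{\it Arithmetic properties of $\ell$-adic \'etale cohomology and nearby
cycles of rigid analytic spaces}, arXiv:2301.01800.

\bibitem{Huber1} R. Huber,
{\it \'Etale cohomology of rigid analytic varieties and adic spaces},
Aspects of Mathematics E30, Vieweg, 1996.

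\bibitem{Huber2} R. Huber,
{\it A finiteness result for the compactly supported cohomology of rigid
analytic varieties}, J. Algebraic Geom. 7 (1998), 313--357.

\bibitem{ItoZou} K. Ito, H. Zou,
{\it Semisimplicity, purity and Mumford-Tate conjecture for hyper-K\"ahler
varieties}, arXiv:2610.07890.

\bibitem{Ito1} T. Ito,
{\it Weight-monodromy conjecture for certain threefolds in mixed
characteristic}, Int. Math. Res. Not. (2004), no. 2, 69--87.

\bibitem{Ito2} T. Ito,
{\it Weight-monodromy conjecture for $p$-adically uniformized varieties},
Invent. Math. 159 (2005), 607--656.

\bibitem{Katz} N. M. Katz,
{\it Exponential sums and differential equations},
Ann. of Math. Studies 124, Princeton University Press, 1990.

\bibitem{KL} N. M. Katz, G. Laumon,
{\it Transformation de Fourier et majoration de sommes exponentielles},
Publ. Math. IH\'ES 62 (1985).

\bibitem{KV} A. Kresch, A. Vistoli,
{\it On coverings of Deligne-Mumford stacks and surjectivity of the Brauer
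map}, Bull. London Math. Soc. 36 (2004), 188--192.

\bibitem{Mieda} Y. Mieda,
{\it On $l$-independence for the \'etale cohomology of rigid spaces over
local fields}, Compos. Math. 143 (2007), 393--422.

\bibitem{Nakkajima} Y. Nakkajima,
{\it A wide class of new examples where the monodromy-weight conjecture
holds}, arXiv:2612.24613.

\bibitem{Ramero} L. Ramero, {\it On a class of \'etale analytic sheaves},
J. Algebraic Geom. 7 (1998), 405--504.

\bibitem{RZ} M. Rapoport, Th. Zink,
{\it \"Uber die lokale Zetafunktion von Shimuravariet\"aten.
Monodromiefiltration und verschwindende Zyklen in ungleicher
Charakteristik}, Invent. Math. 68 (1982), 21--101.

\bibitem{Sabbah} C. Sabbah,
{\it Hypergeometric periods for a tame polynomial},
Port. Math. 63 (2006), 173--226.

\bibitem{Scholze} P. Scholze, {\it Perfectoid spaces},
Publ. Math. IH\'ES 116 (2012), 245--313.

\bibitem{TY} R. Taylor, T. Yoshida,
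{\it Compatibility of local and global Langlands correspondences},
J. Amer. Math. Soc. 20 (2007), 467--493.

\bibitem{Wear} P. Wear,
{\it Perfectoid covers of abelian varieties and the weight-monodromy
conjecture}, Ph.D. thesis, University of California San Diego, 2020.

\end{thebibliography}

\end{document}
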